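\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Exm}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ver}{Ver}

\begin{document}
\title[Integrality and growth of modular parametrizations]{Modular parametrizations characterized by integrality and growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map from the unit disc to an abelian variety over $\Q$ with integral $q$-expansion is a modular parametrization if and only if its Nevanlinna characteristic is $O(\log\frac1{1-r})$. A bound $O((1-r)^{-\theta})$ with any $\theta<1$ already forces the abelian variety generated by the map to be modular. Both bounds are sharp.
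\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbb D$ be the open unit disc with coordinate $q=e^{2\pi i\tau}$. Every series in $1+q\Z[[q]]$ is a product $\prod(1-q^m)^{c(m)}$ with integer exponents, and one would like to recognize the modular ones. Borcherds \cite{Bor} showed that the exponents of the level one forms with Heegner divisor are coefficients of forms of weight $1/2$. Building on Zagier \cite{Zag}, Kim \cite{Kim} obtained such products from the Hauptmoduln of the genus zero groups $\Gamma_0(N)^*$, $N=2,3,5,6$.

In positive genus there is no Hauptmodul, and the basic integral $q$-expansions are the maps to abelian varieties. These have product expansions too. For example, let $\varphi_f$ be the modular parametrization of the elliptic curve $X_0(11)$. By Honda's theorem \cite{Hon}, every point of its formal group over $\Z[[q]]$ can be written uniquely as
\begin{equation}
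\varphi(q)=\sum_{m=1}^\infty\,[c(m)]\,\varphi_f(q^m),\qquad c(m)\in\Z,\tag{$*$}
\end{equation}
where the sum is taken in the group law. Thus $\varphi_f$ plays the part of $1-q$, and again one asks which integral expansions are modular.

Let $A$ be an abelian variety over $\Q$ and let $\cK$ be the fraction field of $\Z[[q]]$. By an {\it integral parametrization} we mean a holomorphic map $\varphi:\mathbb D\to A(\C)$ whose Taylor expansion at $0$ is a point of $A(\cK)$. We write
$$\varphi(q)=\varphi(0)+\exp z(q),\qquad z(q)=\sum_{n\ge1}\frac{a_n}{n}q^n,\qquad a_n\in\Lie A,$$
fix a hermitian norm on $\Lie A_\C$, and put
$$T(r)=\sum_{n\ge1}\frac{|a_n|^2}{n^2}\,r^{2n}.$$
Up to a constant factor, this is the Nevanlinna characteristic of $\varphi$ for the flat metric. We say that $\varphi$ {\it generates} $A$ if $\varphi-\varphi(0)$ lies in no proper abelian subvariety defined over $\Q$. We call $\varphi$ {\it modular} if $\varphi(e^{2\pi i\tau})$ comes from a morphism $X_\Gamma\to A_\C$ for a congruence subgroup $\Gamma\subset SL_2(\Z)$.

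In this article we show that growth alone decides modularity. The following theorem is proved in \S3.

\begin{Thm}\label{main}
Let $\varphi$ be an integral parametrization which generates $A$.
\par\noindent{\rm(i)} If $T(r)=O((1-r)^{-\theta})$ for some $\theta<1$, then $A$ is isogenous over $\Q$ to a product of abelian varieties $A_f$ attached to newforms $f$ of weight $2$.
\par\noindent{\rm(ii)} The map $\varphi$ is modular if and only if $T(r)=O(\log\frac1{1-r})$.
\end{Thm}

Neither bound can be relaxed (Examples \ref{ex1} and \ref{ex2}). In particular, the least exponent of growth of a generating integral parametrization is $0$ when $A$ is modular and is $1$ for every other $A$. The theorem also gives an arithmetic form of the Bloch--Ochiai theorem, in which no growth condition appears.

\begin{Cor}\label{BO}
Let $X\subset A$ be the Zariski closure of the image of an integral parametrization $\varphi$, and let $A_0$ be the identity component of the stabilizer of $X$. Then the image of $\varphi$ in $A/A_0$ is modular. In particular, no integral parametrization is Zariski dense in a subvariety of general type of dimension at least $2$.
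\end{Cor}

The closest published result that we know is the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}. It shows that $\varphi$ is modular if it is already known to come from a subgroup of finite index in $SL_2(\Z)$. In Theorem \ref{main} no group is given. The algebraization theorems of Bost and Charles \cite{BC} apply to discs of radius greater than $1$. The unit disc is the boundary case of their theory, and it carries uncountably many integral parametrizations. The idea of playing the Atkin--Swinnerton-Dyer congruences \cite{ASD} against a bound for the coefficients was used by Li and Long \cite{LL} for one-dimensional spaces of noncongruence cusp forms.

Our proof uses Serre's modularity conjecture, proved in \cite{KW}, and uses \cite{CDT} in its last step. It therefore reproves neither. In \S4 we give a recursion for the exponents in $(*)$, show that the bounds are sharp, and prove Corollary \ref{BO}.

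\section{Preliminaries}

\subsection{Curves in the formal group}
Let $\cA$ be the N\'eron model of $A$ over $\Z$ and let $\Lambda=\Lie\cA$. We have
$$A(\cK)=\cA(\Z[[q]]).$$
Indeed, a $\cK$-point extends by properness to the regular one-dimensional ring $\Z[[q]]\otimes\Q$. By Popescu's theorem \cite{Pop}, $\Z[[q]]$ is a filtered colimit of smooth $\Z$-algebras. The point descends to the generic fibre of one of them, and the N\'eron mapping property applies.

After a translation, an integral parametrization is therefore an element of the group $\cC=\ker(\cA(\Z[[q]])\to\cA(\Z))$ of {\it curves} in the formal group $\widehat\cA$. Let $\cC_p$ be the corresponding group over $\Z_p$. For $\gamma\in\cC$ we write $\log\gamma=\sum a_n(\gamma)q^n/n$. Then $a_n(\gamma)\in\Lambda$, since invariant differentials pull back to integral differentials. Every element of $\Lambda$ occurs as some $a_1(\gamma)$, and the first nonzero coefficient $a_n(\gamma)$ lies in $n\Lambda$. The operators
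$$V_m\gamma=\gamma(q^m),\qquad F_m\gamma=\sum_{\zeta^m=1}\gamma(\zeta q^{1/m})$$
act on $\cC$, and $a_n(F_m\gamma)=a_{mn}(\gamma)$. The same statements hold for $\cC_p$.

For a prime $p$ of good reduction, let $H_p\in\End(\Lambda/p)$ be the differential of the Verschiebung $\Ver_p$ of $\cA\otimes\mathbb F_p$. It is also the $p$-th power map of the Lie algebra and the transpose of the Cartier operator. The Cartier operator commutes with pullback, so
\begin{equation}\label{ASD}
a_{pn}(\gamma)\equiv H_p\,a_n(\gamma)\pmod{p\Lambda}.
\end{equation}

\subsection{Newforms}\label{newforms}
Let $f=\sum f_nq^n$ be a newform of weight $2$, level $N$ and character $\varepsilon$, with coefficient field $E$. Let $A$ be isogenous to $A_f$ with $\End A=\cO_E$. Take the model of $X_1(N)$ on which the cusp $\infty$ is rational. Its map to $A$ gives a modular curve $\varphi_f\in\cC$ with $a_n(\varphi_f)=f_na_1(\varphi_f)$. We identify $\Lie A$ with $E$ so that $a_1(\varphi_f)=1$. Then $\Lambda$ is a fractional ideal.

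We use three facts about $f$. The reciprocal roots of its Euler factor at $p$ have absolute value at most $\sqrt p$. The Rankin--Selberg method gives $\sum|f_n|^2n^{-2-s}\gg1/s$ for $0<s\le1$. Finally, $L(A,s)=\prod_\sigma L(f^\sigma,s)$ holds for every Euler factor \cite{Car}.

\subsection{Quoted theorems}
We shall also apply the following results.
\par\noindent{\bf(A)} (Bost \cite[Theorem 2.3]{Bos}) A subspace of $\Lie A$ whose reduction is stable under $H_p$ for all but finitely many $p$ is the Lie algebra of an abelian subvariety.
\par\noindent{\bf(B)} (Philippon \cite[Th\'eor\`eme 2.1]{Phi}) Let $G$ be an abelian variety embedded in a product of projective spaces. There is a constant $c$ with the following property. Suppose that a form of degree at most $D$ is nonzero on $G$ and vanishes at the origin to order greater than $cD^{\dim G}$ along a subspace $W\subset\Lie G$. Then $W$ lies in the Lie algebra of a proper abelian subvariety.
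\par\noindent{\bf(C)} (Faltings \cite{Fal}) For a prime $\lambda$, the Galois module $V_\lambda A$ is semisimple, with commutant $\End A\otimes\Q_\lambda$.
\par\noindent{\bf(D)} (Ribet \cite[Theorem 4.4]{Rib}, Khare--Wintenberger \cite{KW}) If $A$ is simple over $\Q$ and $\End A\otimes\Q$ contains a number field of degree $\dim A$, then $A$ is isogenous to some $A_f$.
\par\noindent{\bf(E)} (Calegari--Dimitrov--Tang \cite{CDT}) Suppose that a modular form of integral weight on a subgroup of finite index in $SL_2(\Z)$ is holomorphic on the upper half plane, is meromorphic at the cusps, and lies in $\Z[[q]]$. Then it is modular for a congruence subgroup.

\smallskip
Our conventions are as follows.
\par\noindent$\bullet$ Endomorphisms and simplicity are understood over $\Q$.
\par\noindent$\bullet$ $g=\dim A$ and $\End^0A=\End A\otimes\Q\subset\End(\Lie A)$.
\par\noindent$\bullet$ $y=(y_1,\dots,y_g)$ are formal coordinates on $\widehat\cA$ over $\Z$, and $z=\log y=y+\cdots$.
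\par\noindent$\bullet$ $h_\alpha=\exp\circ\,\alpha\circ\log\in\Q[[y]]^g$ for $\alpha\in\End(\Lambda)$.
\par\noindent$\bullet$ $x^n=\prod_p x_p^{v_p(n)}$, where $x_2,x_3,x_5,\dots$ are independent variables.

\section{Proof of Theorem \ref{main}}

We begin with three lemmas. The first is a truncated isogeny criterion, proved by the method of the Chudnovskys \cite{CC}; compare Graftieaux \cite{Gra}.

\begin{Lem}\label{alg}
Let $A$ be simple. There is a constant $\kappa=\kappa(A)$ with the following property. Let $\alpha\in\End(\Lambda)$, let $\Delta$ be a positive integer, and let $B\ge2$ satisfy
$$\|\alpha\|\le B,\qquad\prod_{p|\Delta}p^{1/(p-1)}\le B.$$
If the coefficients of $h_\alpha$ of degree at most $B^\kappa$ lie in $\Z[1/\Delta]$, then $\alpha\in\End^0A$.
\end{Lem}

\begin{proof}
All constants depend only on $A$. Embed $A$ in projective space over $\Q$. Extend $\cO(1)$ to the regular scheme $\cA$ and trivialize it over $\Z[[y]]$. After scaling, the homogeneous coordinates become series $X_i\in\Z[[y]]$, and we may assume $X_0(0)\ne0$. The invariant derivations $\partial/\partial z_j$ preserve $\Z[[y]]$. Hence the coefficient of $z^\nu$ in $X_i$ lies in $\frac1{\nu!}\Z$. This property is preserved by products and by the substitution $z\mapsto\alpha z$. Over $\C$ we have $X_i/X_0=\vartheta_i(z)/\vartheta_0(z)$, where the $\vartheta_i$ are entire, $\vartheta_0(0)=1$ and $|\vartheta_i(z)|\le e^{c(1+|z|^2)}$.

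Put $D=\lceil B^{\kappa_1}\rceil$ with $\kappa_1$ large. For a form $P$ of bidegree $(D,D)$ let
$$\Phi=P\big(X(y),X(h_\alpha(y))\big).$$
There are $\gg D^{2g}$ monomials which are independent on $A\times A$. Vanishing of $\Phi$ to order $D^{3/2}$ imposes $O(D^{3g/2})$ linear conditions. Write these conditions in terms of the Taylor coefficients in $z$ of monomials in the functions $X_i/X_0$ at $z$ and $\alpha z$. Multiplying by $\nu!\,X_0(0)^{2D+|\nu|}$ makes them integral, and Cauchy's inequality bounds the resulting integers by $\exp O(D^{3/2}\log D)$. Siegel's lemma gives a solution $P$, nonzero on $A\times A$, with integer coefficients of size $\exp O(D\log D)$.

Suppose that the graph $W$ of $\alpha$ lies in the Lie algebra of a proper abelian subvariety of $A\times A$. The smallest such subvariety is defined over $\Q$, so it has dimension $g$. Its Lie algebra is then $W$, and $\alpha\in\End^0A$.

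Otherwise (B) shows that the order $M$ of $\Phi$ satisfies $D^{3/2}\le M\ll D^{2g}$. Choose $\kappa$ so large that $M\le B^\kappa$. The leading form of $\Phi$ is the same in the variables $y$ and $z$, so its coefficients lie in $\Z[1/\Delta]\cap\frac1{M!}\Z$. A nonzero coefficient thus has absolute value at least $B^{-M}$.

This leading form is also $X_0(0)^{2D}$ times the leading form of the entire function $P(\vartheta(z),\vartheta(\alpha z))$. Cauchy's inequality with radius $B^{-1}\sqrt{M/D}$ gives
$$B^{-M}\le e^{O(D\log D+M)}\big(BD^{-1/4}\big)^M\le\big(c'BD^{-1/4}\big)^M.$$
This is impossible when $\kappa_1$ is large.
\end{proof}

The second lemma gives $(*)$ for every newform. It is a version of the theorems of Honda \cite{Hon} and Deninger--Nart \cite{DN}. We include a proof because we need it at all primes.

\begin{Lem}\label{prod}
In the setting of \S\ref{newforms}, let $\gamma\in\cC$ and define $c(m)\in E$ by
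\begin{equation}\label{conv}
a_n(\gamma)=\sum_{m|n}m\,c(m)f_{n/m}.
\end{equation}
Then $c(m)\in\Lambda$ for all $m$.
\end{Lem}

\begin{proof}
Fix $p$ and put $\cO=\cO_E\otimes\Z_p$. The ring $R$ of all formal sums $\sum r(n)x^n$ with $r(n)\in\cO$ acts on $\cC_p$, with $x^n$ acting as $V_n$. The map
$$\gamma\mapsto Z(\gamma)=\sum a_n(\gamma)x^n/n$$
is injective and $R$-linear. Choose $\gamma_0\in\cC_p$ such that $a=a_1(\gamma_0)$ generates $\Lambda\otimes\Z_p$ over $\cO$. Successive approximation shows that $\cC_p=R\gamma_0$. Since $\sum c(m)x^m=Z(\gamma)/Z(\varphi_f)$, it is enough to prove that $Z(\gamma_0)\in aR^\times Z(\varphi_f)$.

After applying $\prod_{\ell\ne p}(1-V_\ell F_\ell/\ell)$, we may assume that $Z(\gamma_0)$ involves only $x=x_p$. Then $F_p\gamma_0=u(x)\gamma_0$ with $u\in\cO[[x]]$. From $Z(\gamma_0)=a+\frac xpZ(F_p\gamma_0)$ we obtain
$$Z(\gamma_0)=\frac{pa}{P_0(x)},\qquad P_0=p-xu(x).$$
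The Euler factors of $Z(\varphi_f)$ at $\ell\ne p$ are units of $R$. Its factor at $p$ is $p/P_f(x)$, where $P_f=p-f_px+\varepsilon(p)x^2$. As $\varphi_f\in R\gamma_0$, the series $P_0/P_f$ has bounded coefficients, and its constant term is $1$. It is therefore a unit of $\cO[[x]]$ provided that $P_0$ and $P_f$ have the same number of zeros in $|x|_p<1$, counted over all embeddings $E\to\overline\Q_p$.

Let $\mathcal M$ be the Cartier module of $p$-typical curves of $\widehat\cA\otimes\mathbb F_p$. In characteristic $p$ we have $V_pF_p=p$, so $\gamma_0$ gives a surjection $\cO[[x]]/(P_0)\to\mathcal M$. It is bijective modulo $x$, and $x$ acts injectively on $\mathcal M$. By Nakayama's lemma it is an isomorphism. Hence $P_0$ has $\dim_{\Q_p}(\mathcal M\otimes\Q)$ zeros.

Suppose that the special fibre has toric rank $t$, and that its abelian part has dimension $b$ and $p$-rank $b_0$. The unipotent part contributes only torsion to $\mathcal M$, so $\dim(\mathcal M\otimes\Q)=t+2b-b_0$. On the other hand, the zeros of $P_f$ are the numbers $p/\beta$, where $\beta$ runs over the reciprocal roots of the Euler factor of $L(A,s)$ at $p$. These $\beta$ consist of $t$ roots of unity and the $2b$ Frobenius eigenvalues of the abelian part. Exactly $t+2b-b_0$ of them satisfy $|p/\beta|_p<1$.
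\end{proof}

The third lemma is an eigenvalue estimate of the kind known for GCD sums \cite{ABS}.

\begin{Lem}\label{gcd}
For each prime $p$ let $w_p$ be a probability density on the unit circle, with $w_p\ge c_0>0$ and $|w_p-1|\le C_0p^{-1/2}$. Let $\mu$ be the product of these measures. If $u=\sum u(m)x^m$ has at most $K$ nonzero terms, then for every $\epsilon>0$,
$$\sum|u(m)|^2\ll K^\epsilon\int|u|^2d\mu.$$
The implied constant depends only on $\epsilon$, $c_0$ and $C_0$.
\end{Lem}

\begin{proof}
Fix $0<\eta<1/4$. Put $\eta_p=C_0p^{-1/2}$ and choose $p_0$ so that $\eta_p\le\eta$ for $p\ge p_0$. If $u$ is not a monomial, choose $p$ such that $u=\sum_ju_jx_p^j$ has at least two nonzero parts $u_j$. Let $u_{j_0}$ be a part with the most terms. Fix the other variables, and put $t_0=|u_{j_0}|$ and $t^2=\sum_{j\ne j_0}|u_j|^2$. Since $w_p-1$ has mean zero, for $p\ge p_0$ we have
$$\int|u|^2w_p\ge t_0^2+t^2-\eta_p(2t_0t+t^2)\ge\Big(1-\frac{C_0^2}{\eta p}\Big)t_0^2+(1-2\eta)t^2.$$
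For $p<p_0$ the integral is at least $c_0(t_0^2+t^2)$.

Integrate over the other variables and repeat with each $u_j$. A given monomial is isolated after fewer than $K$ steps, at distinct primes. At most $\log_2K$ of these steps have $j\ne j_0$. The total factor attached to the monomial is therefore
$$\gg_\eta(1-2\eta)^{\log_2K}(\log 3K)^{-O(1/\eta)}.$$
For small $\eta$ this is $\gg K^{-\epsilon}$.
\end{proof}

\subsection*{Proof of (i)}
We compose $\varphi$ with an isogeny and project to a simple factor. We may thus assume that $A$ is simple, that $0\ne\varphi\in\cC$, and that $\End A$ contains the ring of integers $\cO_E$ of the centre $E$ of $\End^0A$. We may also assume $\theta>0$. The hypothesis gives
\begin{equation}\label{ms}
\sum_{n\le Y}|a_n|^2\ll Y^{2+\theta},
\end{equation}
and in particular $|a_n|\ll n^{3/2}$. Let $S$ be the set of good primes $\ell$ for which $H_\ell$ is multiplication by an element of $\cO_E/\ell$. We claim that
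\begin{equation}\label{claim}
\text{$S$ meets every set of primes of positive natural density.}
\end{equation}

By (\ref{ASD}) and (A), the vectors $a_n$ span $\Lie A$. Choose a basis $a_{n_1},\dots,a_{n_g}$ among them, and let $d$ be the index in $\Lambda$ of the lattice it spans. Define $\alpha_\ell\in\End(\Lambda)$ by $\alpha_\ell a_{n_i}=d\,a_{n_i\ell}$. For large $\ell$, (\ref{ASD}) gives $\alpha_\ell\equiv dH_\ell\pmod\ell$.

Put $\delta=(1-\theta)/10$. Call $\ell$ {\it tame} if $|a_{n\ell}|\le\ell^{1-2\delta}$ for all $n\le\ell^\delta$. The indices $n\ell$ occurring here are distinct. By (\ref{ms}), the number of primes in $[L,2L]$ which are not tame is
$$\ll L^{(1+\delta)(2+\theta)-2+4\delta}\le L^{1-3\delta}.$$
Let $\ell$ be large and tame, so that $\|\alpha_\ell\|\ll\ell^{1-2\delta}$. For $n\le\ell^\delta$ the vector $\alpha_\ell a_n-d\,a_{n\ell}$ lies in $\ell\Lambda$ and has norm $O(\ell^{1-\delta/2})$. Therefore
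\begin{equation}\label{exact}
\alpha_\ell a_n=d\,a_{n\ell}\qquad(n\le\ell^\delta).
\end{equation}
The map $\Psi(q_1,\dots,q_g)=\sum_i(F_{n_i}\varphi)(q_i)$ is a change of formal coordinates over $\Z[1/d]$. Comparing logarithms by means of (\ref{exact}), we see that $h_{\alpha_\ell}\circ\Psi$ agrees with $d\sum_i(F_{n_i\ell}\varphi)(q_i)$ up to degree $\ell^{\delta/2}$. So $h_{\alpha_\ell}$ has coefficients in $\Z[1/d]$ up to that degree.

This degree is too small for Lemma \ref{alg}, and we increase it by using larger primes. Fix an integer $J>\max(2,2\kappa/\delta)$. Given a large $L_0$, put $L_i=L_0^{J^i}$. For $0\le i\le g^2+1$ let $W_i$ be the $\Q$-span of the $\alpha_\ell$ with $\ell$ tame and $L_i\le\ell\le L_{g^2+2}$. These spaces decrease and have dimension at most $g^2$, so $W_i=W_{i+1}$ for some $i$. Put $L=L_i$, and let $\ell\in[L,2L]$ be tame.

By Cramer's rule there is a positive integer $\Delta_1\le L^{O(1)}$ such that $\Delta_1\alpha_\ell$ is an integral combination of matrices $\alpha_{\ell'}$ with $\ell'\ge L^J$ tame. Now $h_{\alpha+\beta}$ is the sum of $h_\alpha$ and $h_\beta$ in $\widehat\cA$, and $[\Delta_1]$ is invertible over $\Z[1/\Delta_1]$. Hence $h_{\alpha_\ell}$ has coefficients in $\Z[1/\Delta]$, where $\Delta=d\Delta_1$, up to degree $L^{J\delta/2}\ge L^\kappa$. Moreover
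$$\sum_{p|\Delta}\frac{\log p}{p-1}\le\log\log L+O(1).$$
Lemma \ref{alg} applies with $B=L$ and gives $\alpha_\ell\in\End^0A$.

It follows that $H_\ell$ lies in the reduction of the order $\End^0A\cap\End(\Lambda)$. It also commutes with $\End A$. For large $\ell$ it therefore lies in the centre of that reduction, which is $\cO_E/\ell$. Thus, for arbitrarily large $L$, the set $S$ contains all but $O(L^{1-3\delta})$ of the primes in $[L,2L]$. This proves (\ref{claim}).

\medskip
Put $k=g/[E:\Q]$. We now show that $k=1$, starting with an argument like that of Ogus \cite{Ogu} on ordinary primes. Fix a prime $\lambda$ and embeddings of $\overline\Q\supset E$ into $\C$ and $\overline\Q_\lambda$. Let
$$U=\operatorname{Hom}_{E\otimes\Q_\lambda}(V_\lambda A,\overline\Q_\lambda(1)),$$
a Galois representation of dimension $2k$. For good $p\ne\lambda$, the characteristic polynomial $P_p\in\cO_E[X]$ of $\Frob_p$ on $U$ is the characteristic polynomial of $\Ver_p$ over $E$. It can also be computed on the Dieudonn\'e module. Modulo $p$, the Verschiebung maps that module onto the space of invariant differentials, where it acts by the transpose of $H_p$. So if $p\in S$ and $H_p=a\in\cO_E/p$, then
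\begin{equation}\label{charpoly}
P_p(X)\equiv X^k(X-a)^k\pmod{p\cO_E}.
\end{equation}

Let $G$ be the Zariski closure of the Galois image in $GL(U)\times\mathbb G_m$, the second coordinate being the cyclotomic character $\chi$. It is reductive by (C). By the Chebotarev theorem \cite[Ch.~I]{Ser}, the primes whose Frobenius lies in a nowhere dense, conjugation invariant Zariski closed subset of $G$ have density zero. Together with (\ref{claim}), this shows that the classes $\Frob_p$ with $p\in S$ large are Zariski dense in $G$.

Consider the function $(k\tr(\xi^2)-(\tr\xi)^2)/\chi(\xi)$ of $\xi\in G$. By (\ref{charpoly}) its values on these classes lie in $\cO_E$, and by Weil's bound all their conjugates are bounded. So the function takes finitely many values. Evaluating at the identity, we get
\begin{equation}\label{trace}
k\tr(\xi^2)-(\tr\xi)^2=-2k^2\chi(\xi)\qquad(\xi\in G^0).
\end{equation}

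Let $\omega$ be a vertex of the convex hull of the weights of a maximal torus on $U$, and let $j$ be its multiplicity. The character $\omega^2$ has coefficient $kj-j^2$ on the left of (\ref{trace}). If $\omega^2=\chi$, then $j=2k$. An open subgroup of the Galois group would then act by a square root of $\chi$, contrary to the integrality of Hodge--Tate weights. Hence $j=k$ at every vertex. So there are exactly two weights $\omega\ne\omega'$, each of multiplicity $k$, and (\ref{trace}) gives $\omega\omega'=\chi$.

Let $e=[G:G^0]$ and let $p\in S$ be large. The roots of $P_p$ fall into two groups of $k$. The $e$-th powers are constant in each group, and the two constants have product $p^e$.

Suppose first that $a\ne0$ in (\ref{charpoly}). Choose a prime $\mathfrak p\mid p$ of $\overline\Q$ at which $a$ is a unit. Then one group consists of $\mathfrak p$-units congruent to $a$. Their ratios are $e$-th roots of unity, so they are all equal, say to $\pi$. Since $\pi\bar\pi=p$, the other group consists of $\bar{\mathfrak p}$-units. By (\ref{charpoly}) these too are congruent, and hence equal. So $P_p$ is the $k$-th power of a quadratic polynomial.

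Suppose next that $a=0$. Then $\Ver_p$ factors through Frobenius, so $\Ver_p^2/p$ is an endomorphism. Its eigenvalues are roots of unity of bounded order, by Kronecker's theorem. So $\Frob_p^{e'}$ is a scalar on $U$, for an integer $e'\ge1$ independent of $p$.

We conclude that the characteristic polynomial is the $k$-th power of a quadratic on every component of $G$ on which $\xi^{e'}$ is not identically scalar. Since there are only two weights, $G^0$ acts on $U$ as $U_0\otimes\overline\Q_\lambda^{\,k}$ with $\dim U_0=2$. There are two cases.

\par\noindent{\it Case I. $U_0$ is irreducible.} Each $\xi\in G$ acts as $w\otimes r$ with $r^e$ scalar. Its component contains elements acting as $ww'\otimes r$ for all $w'\in SL(U_0)$. The conclusion above applies to this component. Taking $w'$ generic, we see that $r$ has a single eigenvalue, and so is scalar.

\par\noindent{\it Case II. $U_0=\omega\oplus\omega'$.} Let $G_1$ be the subgroup of index at most $2$ which preserves both weight spaces. An element of $G_1$ acts on them by $(r,r')$, with $r^e$ and $r'^e$ scalar. Its component contains $(\omega(t)r,\omega'(t)r')$ for all $t$ in the torus. Taking $t$ generic, we see in the same way that $r$ and $r'$ are scalar.

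In both cases $U$ is a sum of $k$ copies of a two-dimensional representation of $G$. Then (C) gives $[\End^0A:E]\ge k^2$. But the division algebra $\End^0A$ acts on $\Lie A$, which has dimension $k$ over $E$. So $k^2\le k$, that is, $k=1$. Part (i) now follows from (D).

\subsection*{Proof of (ii)}
If $\varphi$ is modular, then $\sum a_nq^n$ is a vector of cusp forms of weight $2$. Hecke's estimate $\sum_{n\le Y}|a_n|^2\ll Y^2$ gives the required bound for $T(r)$.

Conversely, assume that bound. We first treat the case where $A$ is as in \S\ref{newforms} and $\varphi\in\cC$. We show that only finitely many of the exponents $c(m)$ of $\varphi$ are nonzero. By Lemma \ref{prod} we may replace $\varphi$ by a multiple and assume $c(m)\in\cO_E$. We use the norm $|c|^2=\sum_\sigma|c^\sigma|^2$, so that nonzero exponents have $|c(m)|\ge1$. Put $b(n)=a_n/n$ and
$$\mathcal N(s)=2+\sum_m|c(m)|^2m^{-s}\qquad(0<s\le1).$$
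By partial summation, the hypothesis gives
\begin{equation}\label{energy}
\sum_n|b(n)|^2n^{-s}\ll1/s.
\end{equation}
We must show that $\mathcal N(s)$ is bounded.

We start with a crude estimate. By (\ref{conv}), $c$ is the Dirichlet convolution of $b$ with the inverse $h$ of the sequence $f_n/n$. The function $h$ is supported on cube-free integers, and $|h(n)^\sigma|\le2^{\nu(n)}n^{-1/2}$, where $\nu(n)$ counts distinct prime factors. The sum of $(s/8)^{\nu(n)}$ over the cube-free divisors $n$ of $m$ is at most $(1+s/4)^{\nu(m)}\le m^{s/2}$. The Cauchy--Schwarz inequality with these weights gives
$$\mathcal N(s)\ll\frac1s\sum_n(32/s)^{\nu(n)}n^{-1-s/2}\le\frac1s\,\zeta(1+s/2)^{32/s}.$$
In particular
\begin{equation}\label{crude}
\log\mathcal N(s)\ll s^{-2}.
\end{equation}

Now fix $s$ and an embedding $\sigma$. Let $w_p$ be the probability density on $|x_p|=1$ proportional to
$$\big|1-f_p^\sigma p^{-1-s/2}x_p+\varepsilon^\sigma(p)p^{-1-s}x_p^2\big|^{-2}.$$
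These densities satisfy the hypotheses of Lemma \ref{gcd} uniformly in $s$. The series $u=\sum c(m)^\sigma m^{-s/2}x^m$ converges absolutely on the torus, since $|c(m)^\sigma|\le|c(m)|^2$. Parseval's identity, (\ref{energy}) and the Rankin--Selberg bound give
$$\int|u|^2d\mu=\frac{\sum|b(n)^\sigma|^2n^{-s}}{\sum|f_n^\sigma|^2n^{-2-s}}\ll1.$$

Cut the series $u$ at $Y=\mathcal N(s/4)^{4/s}$. The absolute values of the coefficients with $m>Y$ have sum at most $Y^{-s/4}\mathcal N(s/4)=1$. The number of nonzero terms with $m\le Y$ is at most $Y^{s/4}\mathcal N(s/4)=\mathcal N(s/4)^2$. Both statements use the integrality of the exponents. We apply Lemma \ref{gcd} with $\epsilon=1/64$ to the truncated series and sum over $\sigma$. This gives
$$\log\mathcal N(s)\le C+\tfrac1{32}\log\mathcal N(s/4)$$
with $C$ independent of $s$. After $j$ iterations, (\ref{crude}) yields
$$\log\mathcal N(s)\le2C+O(32^{-j}16^js^{-2}).$$
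Letting $j\to\infty$, we find that $\mathcal N(s)$ is bounded. So $\sum|c(m)|^2<\infty$, and only finitely many $c(m)$ are nonzero. Thus a multiple of the original $\varphi$ is a finite sum $\sum[c(m)]\varphi_f(q^m)$, and is modular.

For general $A$, part (i) and the case just treated give an isogeny $\psi$ such that $\psi\circ\varphi$ is modular, say for $\Gamma$. For $\gamma\in\Gamma$ the difference $\varphi(\gamma\tau)-\varphi(\tau)$ is a constant in $\ker\psi$. Hence $\varphi$ comes from a morphism $X_{\Gamma'}\to A_\C$ for a subgroup $\Gamma'$ of finite index.

Let $t\in\cK$ be an affine coordinate of $\varphi$. It is algebraic over $\C(j)$, where $j$ now denotes the modular invariant. Its coefficients are rational, so it is algebraic over $\Q(j)$. Hence $Q(j)t$ is integral over $\Z[j]$ for some nonzero $Q\in\Z[X]$. This function is holomorphic on the upper half plane, and it lies in the integrally closed ring $\Z((q))$. We multiply it by a power of $\eta(\tau)^{24}$ and apply (E). It follows that $t$ is invariant under a congruence subgroup, and the theorem is proved. \qed

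\begin{Rmk}
The argument does not extend to the multiplicative group, so it does not characterize Borcherds products themselves. The logarithmic derivative of a modular unit is an Eisenstein series, whose $n$-th coefficient has size about $n$. This is exactly the excluded exponent $\theta=1$, at which the congruence (\ref{ASD}) no longer implies an equality.
\end{Rmk}

\section{A recursion formula and some consequences}

By (\ref{conv}), the exponents of a curve are given recursively by
\begin{equation}\label{rec}
c(n)=\frac1n\Big(a_n-\sum_{m|n,\ m<n}m\,c(m)f_{n/m}\Big).
\end{equation}
The proof above shows that the curve is modular exactly when finitely many of these numbers are nonzero.

\begin{Exm}\label{ex1}
Let $A=X_0(11)$, with equation $y^2+y=x^3-x^2-10x-20$ and
$$f=\eta(\tau)^2\eta(11\tau)^2=q-2q^2-q^3+2q^4+q^5+\cdots.$$
The formal curve $-x/y=q$ has $(a_1,\dots,a_5)=(1,0,-1,2,-19)$. Formula (\ref{rec}) gives the exponents $1,1,0,1,-4$.

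In the other direction, we may prescribe the exponents. Let $\rho(r)\ge1$ be any function tending to $\infty$ as $r\to1$, and let $T_f$ be the characteristic of $\varphi_f$. The ratio $T_f(r^m)/\log\frac1{1-r}$ is bounded, and it tends to $0$ locally uniformly on $[0,1)$ as $m\to\infty$. Choose $m_1<m_2<\cdots$ so that the ratio for $m=m_i$ is at most $4^{-i}$ wherever $\rho(r)\le4^i$. It is then $O(4^{-i}\rho(r))$ everywhere. By the triangle inequality, $\varphi=\sum_i\varphi_f(q^{m_i})$ is an integral parametrization with
$$T(r)\ll\rho(r)\log\frac1{1-r}.$$
It has infinitely many nonzero exponents, so it is not modular. Hence the bound in Theorem \ref{main}(ii) is sharp.
\end{Exm}

\begin{Exm}\label{ex2}
Let $A$ be arbitrary. Adding $V_n\gamma$ to a curve leaves $a_1,\dots,a_{n-1}$ unchanged and moves $a_n$ by an arbitrary element of $n\Lambda$. We can thus construct a curve for which $a_1,\dots,a_g$ are independent and $|a_n|\ll n$. It is an integral parametrization which generates $A$, and $T(r)\ll(1-r)^{-1}$. Hence Theorem \ref{main}(i) fails for $\theta=1$.
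\end{Exm}

\begin{proof}[Proof of Corollary \ref{BO}]
We follow the usual proof of the Bloch--Ochiai theorem \cite{Och}, keeping track of the error term on the disc. Both $X$ and $A_0$ are defined over $\Q$, so we may pass to $A/A_0$ and assume that $X$ has finite stabilizer.

Let $\mathcal F$ be the field generated over $\C$ by the coordinates of $z',z'',\dots$. The logarithmic derivative of $\varphi$ is defined over $\mathcal F$. By Kolchin's theory \cite[Ch.~VI]{Kol}, the extension $\mathcal F(\varphi)/\mathcal F$ is strongly normal. Its Galois group is an algebraic subgroup of $A_\C$ acting on $\varphi$ by translation, and its dimension is the transcendence degree of the extension. Since $\varphi$ is a generic point of $X$ over $\C$, this group stabilizes $X$ and is finite. So the coordinates of $\varphi$ are algebraic over $\mathcal F$.

Consequently $T(r)$ is bounded by a constant times $1+\sum_{1\le i\le i_0}\log^+\max_{|q|=r}|z^{(i)}|$ for some $i_0$. By Cauchy's inequality,
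$$T(r)\ll\log^+T(r')+\log\frac1{r'-r}\qquad(\tfrac12<r<r'<1).$$
Borel's growth lemma \cite[Lemma 2.4]{Hay} now gives $T(r)\ll\log\frac1{1-r}$ outside a set on which $\int dr/(1-r)$ is finite. As $T$ is increasing, the bound holds for all $r$ near $1$. Theorem \ref{main}(ii), applied to the abelian subvariety generated by $\varphi-\varphi(0)$, shows that $\varphi$ is modular. In particular $\dim X\le1$. The last assertion follows because a subvariety of general type has finite stabilizer.
\end{proof}

\end{document}
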